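\documentclass{article}

\usepackage{fullpage, amsmath, amssymb, amsthm}

\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mlin}{m_{\mathrm{lin}}}
\newcommand{\mall}{m_{\mathrm{all}}}
\newcommand{\mip}{m_{\mathrm{ip}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The constant in the Johnson-Lindenstrauss lemma is optimal\\ for linear maps, but not for nonlinear ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\eps\to0$ with $\eps=N^{-o(1)}$. We show that the least $m$ such that every $N$-point subset of $\R^d$ has a linear map into $\R^m$ preserving squared distances up to $1\pm\eps$ is $(1+o(1))(1/d+\eps^2/(8\ln N))^{-1}$. Random projection is therefore optimal among linear maps, including the leading constant. It is not optimal among all maps: for these, the constant $8$ drops to a value between $2$ and $8-c$, with $c>0$ absolute. For preserving inner products of unit vectors up to $\pm\eps$, we show that the constant is exactly $2$. The earlier lower bounds were tight only up to unspecified constant factors.
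\end{abstract}

\section{Introduction}
Dimensionality reduction in Euclidean space rests on a result of Johnson and Lindenstrauss \cite{JL84}, which we quote with the constant of Dasgupta and Gupta.

\begin{theorem}[JL lemma \cite{JL84,DG03}]\label{thm:jl}
If $0<\eps<1$ and $m\ge 4(\eps^2/2-\eps^3/3)^{-1}\ln N$, then every $N$-point set $X\subset\R^d$ admits a linear map $f$ into $\R^m$ with
\begin{equation}\label{eqn:jl}
(1-\eps)\|x-y\|^2\le\|f(x)-f(y)\|^2\le(1+\eps)\|x-y\|^2\quad\text{for all }x,y\in X.
\end{equation}
\end{theorem}

Let $\mlin(N,d,\eps)$ be the least $m$ for which every set of at most $N$ points in $\R^d$ has a linear map satisfying \eqref{eqn:jl}, and let $\mlin(N,\eps)$ be its maximum over $d$. Define $\mall(N,\eps)$ in the same way, allowing any map $f:X\to\R^m$. Finally, let $\mip(N,\eps)$ be the least $m$ for which every set $X$ of at most $N$ unit vectors has a map $f:X\to\R^m$ with $|\ip{f(x)}{f(y)}-\ip xy|\le\eps$ for all $x,y\in X$, including $x=y$.

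The orders of magnitude of these quantities are known. Alon \cite{Alon03} showed that the JL lemma is tight up to a factor $O(\log(1/\eps))$. Larsen and Nelson \cite{LN14} removed that factor for linear maps, by finding $d^{O(1)}$ points in $\R^d$ that require $m=\Omega(\min\{d,\eps^{-2}\log d\})$. They later treated arbitrary maps \cite{LN17}. Alon and Klartag \cite{AK17} extended the lower bound to all parameters and to inner products, and Jain \cite{Jain26} recently proved the matching upper bound using linear maps. Thus the optimal dimension is $\Theta(\min\{d,N-1,\eps^{-2}\log(2+\eps^2N)\})$, with or without linearity.

These results do not identify the constant. When $\eps=N^{-o(1)}$, the best upper bound we know of for distances is still the $(8+o(1))\eps^{-2}\ln N$ of Theorem~\ref{thm:jl}, which is attained by a projection chosen without looking at the data. Can a linear map fitted to the data improve on it? Can a nonlinear one? We show that the first answer is no and the second is yes.

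\paragraph{Our Main Contribution:} Suppose that
\begin{equation}\label{eqn:regime}
N\to\infty,\qquad \eps\to0,\qquad \ln(1/\eps)=o(\ln N).
\end{equation}
This includes letting $N\to\infty$ first and $\eps\to0$ afterwards. Then, uniformly in $d$, and with an absolute constant $c>0$,
\begin{gather}
\mlin(N,d,\eps)=(1+o(1))\Big(\frac1d+\frac{\eps^2}{8\ln N}\Big)^{-1},\label{eqn:A}\\
(2-o(1))\,\eps^{-2}\ln N\ \le\ \mall(N,\eps)\ \le\ (8-c)\,\eps^{-2}\ln N,\label{eqn:B}\\
\mip(N,\eps)=(2+o(1))\,\eps^{-2}\ln N.\label{eqn:C}
\end{gather}

\bigskip

Equation \eqref{eqn:A} follows from our main theorem (Theorem~\ref{thm:main}), which holds for all $m$, $d$ and $\eps$. If the best rescaled random projection distorts a fixed vector with probability $p$, then a union bound handles $p^{-1/2}$ points. We show that some set of $d^{2+o(1)}p^{-1/2-o(1)}$ points defeats every linear map. This also gives the exact constant for every fixed $\eps\in(0,1)$ (Corollary~\ref{cor:const}).

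Equations \eqref{eqn:A} and \eqref{eqn:B} separate linear from nonlinear maps in the worst case. We do not determine the constant for $\mall$, and our value of $c$ is tiny. Section~\ref{sec:discussion} returns to this gap.

\begin{remark}
In the distributional problem, one asks for a random linear map that preserves the norm of any one fixed vector with probability $1-\delta$. Its optimal dimension was found up to constants in \cite{JW13,KMN11}, and the sharp threshold $4\eps^{-2}\ln(1/\delta)$ was found by Burr, Gao and Knoll \cite{BGK18}. Rescaled projections are optimal for that problem \cite[Section~2.1]{Naor18}. Such results constrain maps chosen before the data is seen. In all of our lower bounds the point set is fixed first.
\end{remark}

\subsection{Proof overview}
For linear maps we keep the outline of \cite{LN14}: take gaussian points, show that a fixed matrix is likely to fail on them, and then handle all matrices at once. That paper tests only the norms of the points, which cannot give a constant above $4$, and it raises the problem of exploiting their pairwise differences, which are dependent. Lemma~\ref{lem:diff} does this. It shows that the differences of $p^{-1/2-o(1)}$ gaussians are likely to hit any given symmetric set of measure $p$.

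The lower bounds of \cite{LN17,AK17} for arbitrary maps are counting arguments. We use a different method. By attaching $N^{o(1)}$ auxiliary points to each gaussian point, we force any good embedding to be close to a linear map $A$ in mean square. We then exhibit a signed average of inner products on which $A$ errs by about $\sqrt{2\ln N/m}$. The matrix of weights has small operator norm, so passing from $A$ to a nearby nonlinear map hardly changes the average. The weights come from a random geometric graph on a sphere, in the spirit of Feige and Schechtman \cite{FS02}.

For the upper bounds we start from a gaussian matrix with too few rows and repair it. Appending $o(\eps^{-2}\ln N)$ coordinates lets us subtract $\ip{h(x)-h(y)}{x-y}$ from every squared distance, for any $O(\eps)$-Lipschitz map $h$. For inner products, a suitable $h$ comes from gaussian isoperimetry, a tool also used for this purpose in \cite{AK17}. For distances, we show that the endpoints of the most stretched pairs are far from those of the most contracted pairs. We can then pull the former towards local centers and push the latter away from them.

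\section{Preliminaries}
We write $L=\ln N$, and $\gamma$ for the standard gaussian measure. For vectors, $\|\cdot\|$ is the Euclidean norm. For matrices, it is the operator norm, and $\|\cdot\|_F$ is the Frobenius norm. We say \emph{whp} for ``with probability $1-o(1)$''. We use gaussian isoperimetry, the gaussian Poincar\'e inequality, Hermite expansions and Kirszbraun's extension theorem without further reference.

For $1\le m<d$, let $R$ be the squared length of the projection of a uniformly random unit vector of $\R^d$ onto a fixed $m$-dimensional subspace. Define
\[
p(m,d,\eps)=\min_{s\ge0}\ \Pr(|sR-1|>\eps)\in(0,1).
\]
With $\alpha=m/d$ and $0<t<1/\alpha$, put
\[
J(t)=\frac m2\ln\frac1t+\frac{d-m}2\ln\frac{1-\alpha}{1-\alpha t},\qquad\text{so that}\qquad J(1)=0,\quad J'(t)=\frac{m(t-1)}{2t(1-\alpha t)}.
\]

\begin{lemma}\label{lem:beta}
For $t<1$ we have $\Pr(R\le\alpha t)\le e^{-J(t)}$, and for $t>1$ we have $\Pr(R\ge\alpha t)\le e^{-J(t)}$. The density of $R/\alpha$ at $t$ is $\Omega(e^{-J(t)}/d)$.
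\end{lemma}
\begin{proof}
The tail bounds are \cite[Lemma~2.2]{DG03}. The variable $R$ has the beta distribution with parameters $m/2$ and $(d-m)/2$. Its density at $r$ is thus at least $r^{m/2}(1-r)^{(d-m)/2}/B(\frac m2,\frac{d-m}2)$. By Stirling's formula the denominator is $O(\alpha^{m/2}(1-\alpha)^{(d-m)/2})$. Substitute $r=\alpha t$ and use $\alpha\ge1/d$.
\end{proof}

We also need three published results.

\begin{theorem}[\cite{HW87}]\label{thm:vc}
If a family of semialgebraic subsets of a Euclidean space has VC dimension at most $V\ge1$, then for any Borel probability measure some $O(V)$ points meet every member of measure at least $1/6$.
\end{theorem}

\begin{theorem}[{\cite[Lemma~1 and the comment after it]{Oli10}}]\label{thm:oli}
Let $Y_1,\dots,Y_k$ be i.i.d.\ vectors in a separable Hilbert space, with $\|Y_1\|\le M$ and $\|\E Y_1Y_1^*\|\le1$. Then $\|\frac1k\sum_iY_iY_i^*\|\le2$ with probability at least $1-4k^2e^{-k/(24M^2)}$.
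\end{theorem}

\begin{theorem}[{\cite[Example~2.12]{BLM13}}]\label{thm:chaos}
Let $G\in\R^{m\times d}$ have independent $N(0,1/m)$ entries, and let $W=G^TG-I$. For symmetric $M$ and $t>0$,
\[
\Pr\Big(|\mathrm{tr}(WM)|>2\|M\|_F\big(\sqrt{t/m}+t/m\big)\Big)\le2e^{-t}.
\]
\end{theorem}

\section{Proof of main theorem}

\begin{lemma}\label{lem:diff}
Let $0<p<1$, and let $E=-E\subset\R^d$ be a Borel set with $\gamma(E)\ge p$. Let $k\ge2p^{-1/2}e^{3\sqrt{\ln(1/p)}}$, and let $x_1,\dots,x_k,y_1,\dots,y_k$ be independent standard gaussians. With probability at least $1/6$, there are $i,j$ with $(x_i-y_j)/\sqrt2\in E$.
\end{lemma}
\begin{proof}
After intersecting $E$ with a centered ball, we may assume $\gamma(E)=p$. Define
\[
u(x)=\Pr_y\big((x-y)/\sqrt2\in E\big),\qquad\psi(x)=\sqrt{2\ln(1/u(x))}.
\]
Both functions are even, and $\E u=p$. Writing $F=x-\sqrt2E$, we have $u(x)=\gamma(F)$ and $\nabla u(x)=-u(x)\E[y\mid y\in F]$. For a unit vector $\theta$ and $t>0$, Jensen's inequality gives $\exp(t\E[\ip\theta y\mid y\in F])\le e^{t^2/2}/u(x)$. Taking $t=\psi(x)$ yields $\|\nabla u\|\le u\psi$. Hence $\psi$ is $1$-Lipschitz.

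Let $x,y$ be independent standard gaussians, and put $v=(x-y)/\sqrt2$ and $w=(x+y)/\sqrt2$. Condition on $v\in E$. The conditional expectation of $u(x)u(y)$ is at most $p^{-1}(\E u)^2=p$. So with conditional probability at least $3/4$,
\[
\psi(x)^2+\psi(y)^2\ge2\ln(1/4p).
\]
Given $v$, the vector $w$ is still a standard gaussian, and
\[
\psi(x)-\psi(y)=\psi\Big(\frac{v+w}{\sqrt2}\Big)-\psi\Big(\frac{v-w}{\sqrt2}\Big)
\]
is an odd $\sqrt2$-Lipschitz function of $w$. It has mean zero and variance at most $2$, so $|\psi(x)-\psi(y)|\le3$ with conditional probability at least $3/4$. When both events hold, $\psi(x)^2$ and $\psi(y)^2$ are each at least $\ln(1/4p)-6\sqrt{\ln(1/p)}$. This implies $u(x),u(y)\le kp$.

Consequently the event $\mathcal G=\{v\in E,\ u(x)\le kp,\ u(y)\le kp\}$ has probability at least $p/2$. Let $Z$ count the pairs $(x_i,y_j)$ in $\mathcal G$, so that $\E Z\ge k^2p/2\ge2$. Splitting pairs of pairs according to their common indices,
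\[
\E Z^2\le(\E Z)^2+(1+2k\cdot kp)\E Z\le6(\E Z)^2.
\]
By Cauchy-Schwarz, $\Pr(Z>0)\ge1/6$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $1\le m<d$, $0<\eps<1$ and $p=p(m,d,\eps)$.
\begin{enumerate}
\item[(i)] If $\binom N2p<1$, every $N$-point subset of $\R^d$ has a linear map into $\R^m$ satisfying \eqref{eqn:jl}.
\item[(ii)] There is a set $X\subset\R^d$ with no such map and with
\[
|X|=O\Big(d^2\ln(d/p)\,e^{3\sqrt{\ln(1/p)}}\,p^{-1/2}\Big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is the usual union bound for a random projection with the best scaling.

For (ii), fix $A\in\R^{m\times d}$ and let $E_A=\{v:|\|Av\|^2-\|v\|^2|>\eps\|v\|^2\}$. Let $P$ project onto an $m$-dimensional subspace containing the rows of $A$. For a standard gaussian $v$,
\[
\frac{\|Av\|^2}{\|v\|^2}=\frac{\|APv\|^2}{\|Pv\|^2}\cdot\frac{\|Pv\|^2}{\|v\|^2}.
\]
The two factors are independent, and the second is distributed as $R$. Conditioning on the first gives $\gamma(E_A)\ge p$.

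Let $k$ be the least integer allowed in Lemma~\ref{lem:diff}, and call a tuple $(x_1,\dots,x_k,y_1,\dots,y_k)$ a \emph{batch}. Let $\mathcal R_A$ be the set of batches in which some $x_i-y_j$ lies in $E_A$. Since $E_A$ is a symmetric cone, $\mathcal R_A$ has gaussian measure at least $1/6$.

Which of $V$ given batches lie in $\mathcal R_A$ is determined by the signs of $2Vk^2$ affine functions of $A^TA\in\R^{d^2}$. These have at most $(4Vk^2+1)^{d^2}$ sign patterns. So the family $\{\mathcal R_A\}$ has VC dimension $O(d^2\ln(dk))$. By Theorem~\ref{thm:vc}, some $O(d^2\ln(dk))$ batches meet every $\mathcal R_A$. Let $X$ consist of all their points.
\end{proof}

\begin{corollary}\label{cor:const}
Equation \eqref{eqn:A} holds under \eqref{eqn:regime}. Moreover, for fixed $\eps\in(0,1)$ and $N\to\infty$,
\[
\mlin(N,\eps)=(4+o(1))\frac{\ln N}{a-1-\ln a},\qquad\text{where }a=\frac{1-\eps}{2\eps}\ln\frac{1+\eps}{1-\eps}.
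\]
\end{corollary}
\begin{proof}
Fix a small $\delta>0$, and put $m_0=8\eps^{-2}L$ and $m^*=(1/d+1/m_0)^{-1}$. If $\alpha\le1-\delta$ and $x\to0$, the formula for $J'$ gives
\begin{equation}\label{eqn:J}
J(1+x)=(1+o(1))\frac{x^2}4\Big(\frac1m-\frac1d\Big)^{-1}.
\end{equation}

If $m^*\ge(1-2\delta)d$, the identity map gives the upper bound in \eqref{eqn:A} up to a factor $1+O(\delta)$. Otherwise $d>2\delta m_0\to\infty$. Then $m=\lceil(1+\delta)m^*\rceil$ eventually satisfies $\alpha\le1-\delta$ and $(1/m-1/d)^{-1}\ge(1+\delta)m_0$. Taking $s=1/\alpha$, Lemma~\ref{lem:beta} and \eqref{eqn:J} give $p\le N^{-2-2\delta+o(1)}$, and Theorem~\ref{thm:main}(i) applies.

For the lower bound we may pass to a subspace and assume $d\le m_0/\eps=N^{o(1)}$, which changes $m^*$ by a factor $1+o(1)$. Let $1\le m\le(1-\delta)m^*$. Then $\alpha\le1-\delta$ and $(1/m-1/d)^{-1}\le(1-\delta)m_0$. Put $\eps'=(1+\delta/4)\eps$. For any $s$, the set $\{t:|s\alpha t-1|\le\eps\}$ misses one of the intervals $[1-\eps',1-\eps)$ and $(1+\eps,1+\eps']$. The density bound of Lemma~\ref{lem:beta} and \eqref{eqn:J} now give $p\ge N^{-2+\delta-o(1)}$. Hence the set in Theorem~\ref{thm:main}(ii) has fewer than $N$ points. Letting $\delta\to0$ proves \eqref{eqn:A}.

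For fixed $\eps$, put $a'=a(1+\eps)/(1-\eps)$ and $I(t)=(t-1-\ln t)/2$. Then $a<1<a'$ and $I(a)=I(a')$. We always have $J(t)\ge mI(t)$. Choosing $s$ so that the set above is $[a,a']$ therefore gives $p\le2e^{-mI(a)}$ for every $d$. Conversely, take $d=\lceil L^2\rceil$ and $m=O(L)$, so that $J(t)=(1+o(1))mI(t)$ for $t$ near $a$ or $a'$. For any $s$, the set misses $[a-\delta,a)$ or $(a',a'+\delta]$, so $p\ge N^{-o(1)}e^{-m(I(a)+O_\eps(\delta))}$. By Theorem~\ref{thm:main}, the threshold is $mI(a)=(2+o(1))L$.
\end{proof}

\section{Lower bound for arbitrary maps}
In this section we assume \eqref{eqn:regime}, fix $\delta\in(0,1/10)$, and set
\[
m=\lfloor(2-10\delta)\eps^{-2}L\rfloor,\qquad k=\lceil N^{1-\delta}\rceil,\qquad\eps_1=\eps+5\eps^2.
\]
Call $f:Y\to\R^m$ an \emph{$\eta$-sketch} of $Y\subset\R^d$ if
\[
|\ip{f(x)}{f(y)}-\ip xy|\le\eta\|x\|\|y\|\quad\text{for all }x,y\in Y.
\]
Maps on unit vectors extend homogeneously. So to show $\mip(N,\eps)>m$, it suffices to find at most $N$ vectors with no $\eps$-sketch. If $x$, $y$ and $x\pm y$ lie in $Y$, expanding the square shows that every $\eta$-sketch satisfies
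\begin{equation}\label{eqn:add}
\|f(x\pm y)-(f(x)\pm f(y))\|^2\le\eta(\|x\pm y\|+\|x\|+\|y\|)^2\le8\eta(\|x\|^2+\|y\|^2).
\end{equation}

Let $b=\lceil\eps L\rceil$, $\nu=\lceil4\log_2(1/\eps)\rceil$, $q=2^\nu$ and $d=bq$. Then $m=o(d)$ and $d=N^{o(1)}$. Split the coordinates of $\R^d$ into $q$ blocks of size $b$, indexed by $s\in\{0,1\}^\nu$. Write $x_{[s]}$ for $x$ with all blocks except block $s$ set to zero. Let $D_s$ be the orthogonal map that multiplies each block $s'$ by $(-1)^{\ip s{s'}}$.

Let $\bar x$ be obtained by rounding each coordinate of $x$ to the nearest element of $Q=\eps\mathbb Z\cap[-1/\eps,1/\eps]$, breaking ties towards zero. Rounding commutes with $D_s$, and a standard gaussian $g\in\R$ has $\E(\bar g-g)^2\le\eps^2$. Let $Y_0$ be the set of vectors in $Q^d$ that are supported on a single block. Then $|Y_0|\le q(3/\eps^2)^b=N^{o(1)}$.

The auxiliary points are the intermediate values of the fast Walsh-Hadamard transform. Put $x^{0,s}=x_{[s]}$. For $1\le l\le\nu$, and for $s,s'$ that differ only in bit $l$ with $s_l=0$, put
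\[
x^{l,s}=x^{l-1,s}+x^{l-1,s'},\qquad x^{l,s'}=x^{l-1,s}-x^{l-1,s'}.
\]
Then $x^{\nu,s}=D_sx$ and $\sum_s\|x^{l,s}\|^2=2^l\|x\|^2$. Let $\mathcal B(x)$ be the set of all the vectors $(\bar x)^{l,s}$. It has at most $q(\nu+1)$ elements.

\begin{lemma}\label{lem:linear}
Let $f_0$ be an $\eps_1$-sketch of $Y_0$. There are a matrix $A\in\R^{m\times d}$ with $\|A\|_F^2=(1+O(\eps))d$ and a function $\Delta\ge0$ with $\int\Delta\,d\gamma=O(\nu^2\eps d)$ that have the following property. For every $x\in\R^d$, every $\eps_1$-sketch $f$ of $Y_0\cup\mathcal B(x)$ that extends $f_0$ satisfies
\[
\frac1q\sum_s\|f(D_s\bar x)-AD_sx\|^2\le\Delta(x).
\]
\end{lemma}
\begin{proof}
Fix a block $s$ and identify it with $\R^b$. Let $F(g)=f_0(\bar g)$, and let $w_i$ be the squared $L^2(\gamma)$ norm of the degree $i$ part of the Hermite expansion of $F$. If $g,g'$ are $\rho$-correlated standard gaussians, the sketch property gives
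\[
\sum_{i\ge0}\rho^iw_i=\E\ip{F(g)}{F(g')}=\rho b+O(\eps b).
\]
Taking $\rho=1$ gives $\sum_iw_i=b+O(\eps b)$. Taking $\rho=\pm1/2$ gives
\[
\frac b2-O(\eps b)\le\sum_{i\text{ odd}}2^{-i}w_i\le\frac{w_1}2+\frac18\sum_{i\ne1}w_i.
\]
Hence $w_1=b+O(\eps b)$ and $\sum_{i\ne1}w_i=O(\eps b)$. Define $A$ on block $s$ to be the degree one part of $F$, which is a linear map of squared Frobenius norm $w_1$. Summing over blocks, $\|A\|_F^2=(1+O(\eps))d$.

Now let $e_l^2=2^{-l}\sum_s\|f((\bar x)^{l,s})-Ax^{l,s}\|^2$. The value $e_0$ depends only on $f_0$ and $x$, and $\int e_0^2\,d\gamma=O(\eps d)$ by the previous paragraph. The map $(z,z')\mapsto(z+z',z-z')$ doubles the sum of squared norms. So \eqref{eqn:add} and the triangle inequality give $e_l\le e_{l-1}+\sqrt{8\eps_1}\|\bar x\|$. We may therefore take $\Delta(x)=2e_0^2+16\nu^2\eps_1\|\bar x\|^2$.
\end{proof}

For a sequence $z=(z_1,\dots,z_k)$ of vectors, write $|z|^2=\frac1k\sum_i\|z_i\|^2$. Linear maps and rounding act on sequences term by term.

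\begin{lemma}\label{lem:robust}
Let $A\in\R^{m\times d}$ satisfy $\|A\|_F^2=(1+O(\eps))d$. Let $x=(x_i)$ and $y=(y_j)$ consist of $2k$ independent standard gaussians in $\R^d$. Whp, uniformly in $A$, there are no sequences $z,z'$ in $\R^m$ with
\[
|z-Ax|^2+|z'-Ay|^2\le\sqrt\eps\,d\qquad\text{and}\qquad|\ip{z_i}{z'_j}-\ip{\bar x_i}{\bar y_j}|\le\eps_1\|\bar x_i\|\|\bar y_j\|\ \text{ for all }i,j.
\]
\end{lemma}
\begin{proof}
Let $\beta=(1+\delta)\eps$, so that $m\beta^2/2\le(1-3\delta)L$. Let $P$ project onto an $m$-dimensional subspace containing the rows of $A$. For independent standard gaussians $g,g'\in\R^d$, let $t$ be the cosine of the angle between $Pg$ and $Pg'$. Define
\[
\mu=\Pr(\beta\le|t|\le\beta+\eps^2),\qquad\phi(g,g')=\mu^{-1}\,\mathrm{sign}(t)\,\mathbf 1[\beta\le|t|\le\beta+\eps^2].
\]
The density of $t$ is at least $\frac12(1-t^2)^{m/2}$. Hence $\mu\ge N^{-1+3\delta-o(1)}$, and eventually $k\mu\ge N^\delta$. For almost every fixed $g$ we have $\E_{g'}|\phi|=1$ and $\E_{g'}\phi^2=1/\mu$.

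\emph{The operator norm.} By the Funk-Hecke formula, the nonzero eigenvalues of the kernel $\phi$ on $L^2(\gamma)$ are among the numbers $\E[\phi\,G_n(t)]$, where $G_n$ is the Gegenbauer polynomial for $S^{m-1}$ with $G_n(1)=1$. The term $n=0$ vanishes. For $n\ge1$, use Laplace's formula
\[
G_n(t)=\E\big(t+\mathrm i\sqrt{1-t^2}\,\xi\big)^n,
\]
where $\xi$ is one coordinate of a uniform point of $S^{m-2}$ (see \cite[Chapter~2]{AH12} for both formulas). It gives $|G_n(t)|\le(t^2+1/(m-1))^{1/2}$. Since $1/m=o(\eps^2)$, the kernel has norm at most $2\beta$.

Apply Theorem~\ref{thm:oli} to the vectors $\phi(x_i,\cdot)/(2\beta)\in L^2(\gamma)$. Here $k/M^2=4\beta^2k\mu\ge N^{\delta-o(1)}$. Passing to their Gram matrix, we find that whp the vector $Y(g')=k^{-1/2}(\phi(x_i,g'))_{i\le k}$ satisfies $\|\E_{g'}YY^T\|\le8\beta^2$.

Replace $Y(g')$ by zero whenever it has more than $2k\mu$ nonzero entries. This preserves the last bound and ensures $\|Y\|^2\le2/\mu$. By the Chernoff bound, whp it changes none of the vectors $Y(y_j)$. Apply Theorem~\ref{thm:oli} again, conditionally on $x$, to the vectors $Y(y_j)/(\sqrt8\beta)$. Whp the matrix $(\phi(x_i,y_j))_{i,j}$ has norm at most $4\beta k$. Then the bilinear form
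\begin{equation}\label{eqn:Gamma}
\Gamma(z,z')=\frac1{k^2}\sum_{i,j}\phi(x_i,y_j)\ip{z_i}{z'_j}\qquad\text{satisfies}\qquad|\Gamma(z,z')|\le4\beta\,|z|\,|z'|
\end{equation}
for sequences in any Euclidean space.

\emph{The main term.} By rotation invariance, $\E[\phi(g,g')\,g'g^T]=\lambda P$ for a scalar $\lambda$. Taking traces gives $\lambda m=(\E\|Pg\|)^2\,\E[\phi t]$, so $\lambda=(1+o(1))\beta$. Therefore
\[
\E\big[\Gamma(Ax,Ay)-\Gamma(x,y)\big]=\lambda(\|A\|_F^2-m)=(1+o(1))\beta d.
\]
An average $k^{-2}\sum_{i,j}\chi(x_i,y_j)$ has variance at most $2\E\chi^2/k$. If $|\chi(g,g')|\le d^{O(1)}|\phi(g,g')|\|g\|\|g'\|$, this is at most $d^{O(1)}/(k\mu)=N^{-\Omega(\delta)}$. Note that $\|\bar g\|\le2\|g\|$ and $\E[|\phi|\|\bar g\|\|\bar g'\|]\le\E\|\bar g\|^2=(1+o(1))d$. So Chebyshev's inequality shows that whp
\begin{equation}\label{eqn:mainterm}
\Gamma(Ax,Ay)-\Gamma(x,y)=(1+o(1))\beta d,\qquad\frac1{k^2}\sum_{i,j}|\phi(x_i,y_j)|\,\|\bar x_i\|\|\bar y_j\|\le(1+o(1))d.
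\end{equation}
Whp we also have $|x|^2,|y|^2,|Ax|^2,|Ay|^2\le2d$ by Chebyshev's inequality, and $|\bar x-x|^2,|\bar y-y|^2\le\eps d$ by Markov's.

Suppose now that $z,z'$ exist. By \eqref{eqn:Gamma} and the first part of \eqref{eqn:mainterm},
\[
\Gamma(z,z')-\Gamma(\bar x,\bar y)=\Gamma(Ax,Ay)-\Gamma(x,y)+O(\beta\eps^{1/4}d)=(1+\delta+o(1))\eps d.
\]
By the assumption on inner products and the second part of \eqref{eqn:mainterm}, the left side is at most $(1+o(1))\eps d$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:lower}
Under \eqref{eqn:regime}, both $\mip(N,\eps)$ and $\mall(N,\eps)$ are at least $(2-o(1))\eps^{-2}\ln N$.
\end{theorem}
\begin{proof}
Fix an $\eps_1$-sketch $f_0$ of $Y_0$, and take $A,\Delta$ from Lemma~\ref{lem:linear}. Draw a gaussian batch $(x,y)$, and let $Y(x,y)$ be the union of the $2k$ sets $\mathcal B(x_i)$ and $\mathcal B(y_j)$. We claim that whp $f_0$ does not extend to an $\eps_1$-sketch of $Y_0\cup Y(x,y)$.

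Since $\nu^2\eps=o(\sqrt\eps)$, whp $\frac1k\sum_i(\Delta(x_i)+\Delta(y_i))\le\sqrt\eps\,d/2$. In that case any extension $f$ satisfies
\[
|f(D_s\bar x)-AD_sx|^2+|f(D_s\bar y)-AD_sy|^2\le\sqrt\eps\,d
\]
for at least half of the indices $s$. On the other hand, each $(D_sx,D_sy)$ is itself a gaussian batch. By Markov's inequality, whp the conclusion of Lemma~\ref{lem:robust} holds for more than half of these batches. The two statements are incompatible, which proves the claim.

Fix an $\eps^2$-net of size at most $(5/\eps^2)^m$ in the ball of radius $2$ in $\R^m$. Let $\mathcal F$ be the family of $\eps_1$-sketches $f_0$ of $Y_0$ for which $f_0(w)/\|w\|$ lies in the net for all $w\ne0$. Then $|\mathcal F|\le\exp(N^{o(1)})$. Draw $T=N^{o(1)}$ independent batches, where $2^T>|\mathcal F|$, and let $Y$ be the union of $Y_0$ and their sets $Y(x,y)$. By the claim and a union bound, with positive probability no member of $\mathcal F$ extends to an $\eps_1$-sketch of $Y$.

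But any $\eps$-sketch of $Y$ becomes such an extension once its values on $Y_0$ are rounded to the net. So $Y$ has no $\eps$-sketch, and $|Y|\le N^{1-\delta+o(1)}\le N$. As $\delta$ was arbitrary, this proves the bound for $\mip$.

Finally, $\mall(2N,\eps)\ge\mip(N,\eps)$. Indeed, let $X$ consist of unit vectors, let $f$ satisfy \eqref{eqn:jl} on $X\cup-X$, and put $F(x)=(f(x)-f(-x))/2$. Then
\[
8\ip{F(x)}{F(y)}=\|f(x)-f(-y)\|^2+\|f(-x)-f(y)\|^2-\|f(x)-f(y)\|^2-\|f(-x)-f(-y)\|^2.
\]
This differs from $8\ip xy$ by at most $2\eps(\|x+y\|^2+\|x-y\|^2)=8\eps$.
\end{proof}

\section{Upper bounds by nonlinear maps}
In this section we assume only that $N\to\infty$ and $\eps\to0$. Let $X\subset\R^d$ have $N$ points, let $m=\Theta(\eps^{-2}L)$, and take $G$ and $W=G^TG-I$ as in Theorem~\ref{thm:chaos}. For $x,y\in X$ we write $v=x-y$.

\begin{lemma}\label{lem:repair}
Fix $G$ and a map $h:X\to\R^d$. There is a map $f:X\to\R^{m+m'}$ with $m'=O(\eps^{-3/2}L)$ such that the following hold.
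\begin{enumerate}
\item[(i)] If $h$ is $O(\eps)$-Lipschitz and $\ip{Wv}v=O(\eps)\|v\|^2$ for all pairs, then
\[
\|f(x)-f(y)\|^2-\|v\|^2=\ip{Wv}v-\ip{h(x)-h(y)}v+O(\eps^{5/4})\|v\|^2.
\]
\item[(ii)] If $X$ consists of unit vectors, and $\|h(x)\|$ and $\ip{Wx}y$ are $O(\eps)$ throughout, then
\[
\ip{f(x)}{f(y)}-\ip xy=\tfrac12\ip{Wx-h(x)}y+\tfrac12\ip{Wy-h(y)}x+O(\eps^{5/4}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\xi(x)=x-h(x)/(2\sqrt\eps)$. By Theorem~\ref{thm:jl}, some linear map $\Pi$ into $\R^{m'}$ satisfies \eqref{eqn:jl} on $\{0\}\cup\xi(X)$ with error $\eps^{3/4}$. Define
\[
f(x)=\Big(\sqrt{1-\sqrt\eps}\;Gx,\ \ \eps^{1/4}\,\Pi\xi(x)\Big).
\]
In case (i), the first component contributes $(1-\sqrt\eps)\|v\|^2+\ip{Wv}v+O(\eps^{3/2})\|v\|^2$ to the squared distance. The second contributes $\sqrt\eps\|v\|^2-\ip{h(x)-h(y)}v+O(\eps^{5/4})\|v\|^2$. Case (ii) is the same expansion, using $\ip{\Pi\xi(x)}{\Pi\xi(y)}=\ip{\xi(x)}{\xi(y)}+O(\eps^{3/4})$.
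\end{proof}

\begin{theorem}\label{thm:ip}
$\mip(N,\eps)\le(2+o(1))\eps^{-2}\ln N$.
\end{theorem}
\begin{proof}
Fix $\delta>0$, let $m=\lceil(2+\delta)\eps^{-2}L\rceil$, and let $X$ consist of unit vectors. For each $x\in X$,
\[
Wx=(\|Gx\|^2-1)x+\|Gx\|\,g_x/\sqrt m,
\]
where $g_x$ is a standard gaussian in $x^\perp$. The set
\[
K_x=\big\{g\in x^\perp:|\ip gy|\le\sqrt{2\ln(4N)}\text{ for all }y\in X\big\}
\]
has gaussian measure at least $1/2$. By isoperimetry, $g_x$ is within $2\sqrt L$ of $K_x$ with probability at least $1-N^{-2}$. So whp, for every $x$, there is $r_x$ with $\|r_x\|\le2\sqrt L$ and $g_x-r_x\in K_x$. By Theorem~\ref{thm:chaos}, whp we also have $\|Gx\|^2=1+O(\eps)$ for every $x$.

Put $h(x)=(\|Gx\|^2-1)x+\|Gx\|\,r_x/\sqrt m$. Then $\|h(x)\|=O(\eps)$, and for all $x,y\in X$,
\[
|\ip{Wx-h(x)}y|\le(1+o(1))\sqrt{2L/m}\le\frac{(1+o(1))\,\eps}{\sqrt{1+\delta/2}}.
\]
Lemma~\ref{lem:repair}(ii) finishes the proof.
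\end{proof}

For distances, $h$ must be Lipschitz. The next lemma supplies centers that vary in a Lipschitz way. Its proof is a form of the regularization of Lasry and Lions \cite{LL86}.

\begin{lemma}\label{lem:center}
Let $H\subset\R^d$ be finite and nonempty, and let $r(x)=\mathrm{dist}(x,H)$. There are probability measures $\pi_x$ on $H$, with means $\zeta(x)$, such that $\zeta$ is $2$-Lipschitz, $\|x-\zeta(x)\|\le r(x)$, and $\E_{z\sim\pi_x}\|x-z\|^2\le2r(x)^2$.
\end{lemma}
\begin{proof}
Choose $\pi_x$ to minimize
\[
\|x-\E_\pi z\|^2+\E_\pi\|x-z\|^2=\|2x-\E_\pi z\|^2+\E_\pi\|z\|^2-2\|x\|^2.
\]
A point mass shows that the minimum is at most $2r(x)^2$. The first term on the left is at most the second, so both inequalities follow. The right side shows that $\zeta(x)$ minimizes $\|2x-w\|^2+\Psi(w)$ over $w$, where $\Psi(w)=\min\{\E_\pi\|z\|^2:\E_\pi z=w\}$. This function is closed and convex, so its proximal map is $1$-Lipschitz.
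\end{proof}

\begin{theorem}\label{thm:nonlinear}
There is an absolute constant $c>0$ such that $\mall(N,\eps)\le(8-c)\eps^{-2}\ln N$ for all sufficiently small $\eps$ and sufficiently large $N$.
\end{theorem}
\begin{proof}
Fix an absolute constant $\theta>0$ so small that
\[
\sqrt{3\theta}+\sqrt{2(1-2^{-12})}<\tau:=\sqrt{2-\theta/2}.
\]
Then $\tau>1.4$. Put $\kappa=(\sqrt2-\tau)/21$ and $m=\lceil4(\sqrt2-\kappa/4)^2\eps^{-2}L\rceil$.

Before drawing $G$, choose $H\subset X$ with $|H|\le\lceil2N^\theta L\rceil$ that contains one of the $\lceil N^{1-\theta}\rceil$ nearest points to each $x\in X$. A random sample works with positive probability. Take $r,\pi,\zeta$ from Lemma~\ref{lem:center}. For each $x$, at most $N^{1-\theta}$ points $y\in X$ satisfy $\|x-y\|<r(x)$.

Write $Z(M)=\mathrm{tr}(WM)/\sqrt{4L/m}$. For distinct $x,y$, let $u=v/\|v\|$ and $Z_{xy}=Z(uu^T)$. By Theorem~\ref{thm:chaos} with $t=aL+\sqrt L$, any family of at most $N^a$ symmetric matrices chosen before $G$ satisfies whp
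\begin{equation}\label{eqn:family}
|Z(M)|\le(\sqrt a+o(1))\|M\|_F\quad\text{for all its members }M.
\end{equation}
We apply this to five families below and fix a $G$ that works for all of them. First, $|Z_{xy}|\le\sqrt2+o(1)$ for all pairs. Call a pair \emph{critical} if $|Z_{xy}|\ge\tau$, and call the sign of $Z_{xy}$ its sign.

\emph{Critical pairs are long.} At most $N^{2-\theta}$ ordered pairs have $\|v\|<r(x)$. By \eqref{eqn:family}, none of them is critical. Thus every critical pair satisfies
\begin{equation}\label{eqn:long}
r(x),r(y)\le\|v\|.
\end{equation}

\emph{Critical pairs are nearly orthogonal to $H-H$.} There are at most $N^{3\theta}$ unit vectors $w$ in the directions of $H-H$. For each pair such that $t=\ip uw^2\ge1/64$ for some such $w$, fix one. Since $\|uu^T-tww^T\|_F^2=1-t^2$, applying \eqref{eqn:family} to the matrices $ww^T$ and to the matrices $uu^T-tww^T$ gives
\[
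|Z_{xy}|\le\sqrt{3\theta}+\sqrt{2(1-2^{-12})}+o(1)<\tau.
\]
So a critical pair has $|\ip u{z-z'}|\le\|z-z'\|/8$ for all $z,z'\in H$. Average this over $z\sim\pi_x$ and $z'\sim\pi_y$. Lemma~\ref{lem:center} and \eqref{eqn:long} give
\begin{equation}\label{eqn:orth}
|\ip{\zeta(x)-\zeta(y)}v|\le\frac{1+2\sqrt2}8\|v\|^2\le\frac12\|v\|^2.
\end{equation}

\emph{Critical pairs of opposite signs are separated.} For unit vectors $u,u'$ at angle $\omega$, we have $\|uu^T-u'u'^T\|_F=\sqrt2\sin\omega$. Since $\sqrt6<2.5$, applying \eqref{eqn:family} with $a=3$ gives
\begin{equation}\label{eqn:triple}
|Z_{xy}-Z_{xy'}|\le2.5\sin\angle(y-x,\,y'-x)\quad\text{whenever }y,y'\ne x.
\end{equation}
Let $(x,y)$ and $(x',y')$ be critical with opposite signs, and suppose that $\|x-x'\|\le r(x')/10$. By \eqref{eqn:long}, $\|x-x'\|\le\|x'-y'\|/10$. Hence $y'\ne x$, and the angle at $y'$ between $x$ and $x'$ has sine at most $1/10$. Applying \eqref{eqn:triple} at $x$ and at $y'$,
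\[
2.8<2\tau\le|Z_{xy}-Z_{x'y'}|\le|Z_{xy}-Z_{xy'}|+|Z_{y'x}-Z_{y'x'}|\le2.5+0.25,
\]
which is impossible. By symmetry,
\begin{equation}\label{eqn:sep}
\|x-x'\|>\max\{r(x),r(x')\}/10.
\end{equation}
In particular $x\ne x'$, so all critical pairs containing a given point $x$ have the same sign $\sigma(x)$.

\emph{The correction.} On the endpoints of critical pairs, define $h_0(x)=\sigma(x)(x-\zeta(x))$. This map is $3$-Lipschitz on each sign class. For endpoints of opposite signs, \eqref{eqn:sep} gives
\[
\|h_0(x)-h_0(x')\|\le r(x)+r(x')\le20\|x-x'\|.
\]
By Kirszbraun's theorem, $h_0$ extends to a $20$-Lipschitz map on $X$. Put $S_{xy}=\ip{h_0(x)-h_0(y)}v/\|v\|^2$. Then $|S_{xy}|\le20$ for all pairs. For a critical pair, \eqref{eqn:orth} shows that $S_{xy}$ has the sign of $Z_{xy}$ and that $|S_{xy}|\ge1/2$.

Consequently $|Z_{xy}-\kappa S_{xy}|\le\sqrt2-\kappa/2+o(1)$ for critical pairs, using $20\kappa<\tau$. For all other pairs, this quantity is at most $\tau+20\kappa=\sqrt2-\kappa$. Apply Lemma~\ref{lem:repair}(i) with $h=\kappa\sqrt{4L/m}\,h_0$. The relative error in every squared distance is at most
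\[
\sqrt{4L/m}\,\big(\sqrt2-\kappa/2+o(1)\big)+O(\eps^{5/4})<\eps,
\]
and the target dimension is $(4(\sqrt2-\kappa/4)^2+o(1))\eps^{-2}L$.
\end{proof}

Theorems~\ref{thm:lower}, \ref{thm:ip} and~\ref{thm:nonlinear} together prove \eqref{eqn:B} and \eqref{eqn:C}.

\section{Discussion}\label{sec:discussion}
The main question we leave open is the constant for $\mall$. We conjecture that the lower bound is correct, that is, $\mall(N,\eps)=(2+o(1))\eps^{-2}\ln N$ under \eqref{eqn:regime}. Nonlinear maps would then save exactly a factor of four. In the proof of Theorem~\ref{thm:ip}, squared norms are preserved up to $O(\eps^{5/4})$, so the conjectured dimension does suffice for unit vectors whose pairwise inner products are at most $o(1)$. The difficulty with general sets is that a correction made for long distances also changes the short ones. Theorem~\ref{thm:nonlinear} avoids this only by making the correction very small.

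A second question concerns $\eps=N^{-\Omega(1)}$. Theorem~\ref{thm:main} still applies there, but its factor $d^2$ is no longer negligible. The order of magnitude in that range is given by \cite{AK17,Jain26}, and we do not know the leading constants.

\end{document}
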